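\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\begin{document}
\title{Infinity-Harmonic Functions and Their Gradients at the Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small \textsc{Abstract:} \textsf{We find the optimal boundary regularity for the Infinity-Laplace Equation in the plane. If the domain and the boundary values are of class $C^2$, the gradient is H\"older continuous up to the boundary with an exponent $\alpha\approx 0.118$, determined by an eigenvalue of Hermite's equation. No larger exponent is possible, even on a straight side with linear boundary values. Thus the interior $C^{1,1/3}$-regularity does not extend to the boundary.}}

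\bigskip

{\small \textsf{AMS Classification 2020}: 35J94, 35B65, 35J25, 35J70.}

\section{Introduction}

The $\infty$-Laplace Equation
$$\Delta_\infty u\,\equiv\,u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}\,=\,0$$
was introduced by G. Aronsson \cite{A1} in the study of Lipschitz extensions. Its viscosity solutions, the $\infty$-\emph{harmonic functions}, are determined by their boundary values and are limits of $p$-harmonic functions, see \cite{J} and \cite{BDM}.

In the interior of a plane domain the H\"older regularity is now understood. O. Savin \cite{S} proved that the gradient is continuous, and L. Evans and Savin \cite{ES} that it is H\"older continuous. Recently K. Xu \cite{X} reached the class $C^{1,1/3}_{loc}$; see \cite{STU} for uniform estimates. This is optimal because of Aronsson's solution $|x|^{4/3}-|y|^{4/3}$, cf. \cite{A2}. For interior estimates in higher dimensions see \cite{O}.

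Much less is known at the boundary. C. Wang and Y. Yu \cite{WY} proved that, in the plane, the gradient is continuous up to the boundary when the domain and the data are of class $C^2$. G. Hong \cite{H} showed that the class $C^1$ is not enough. As far as we know, no H\"older estimate up to the boundary has been available for general smooth data. Whether the exponent $1/3$ persists at the boundary is recorded as an open problem in \cite[Section 7]{WJ}. We shall prove a H\"older estimate and show that its exponent, which is far below $1/3$, is the best possible.

\paragraph{Notation.} Let $\Omega\subset\mathbb R^2$ be a bounded domain of class $C^2$ and let $g\in C^2(\mathbb R^2)$ have finite norm $\|g\|_{C^2}$. We study the solution $u\in C(\overline\Omega)$ of
\begin{equation}\label{dir}
\begin{cases}\Delta_\infty u=0&\text{in }\Omega,\\ \phantom{\Delta_\infty}u=g&\text{on }\partial\Omega.\end{cases}
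\end{equation}
Points are written as $z=(x,y)$. The \emph{values} of a gradient are denoted by
$$\xi=(\xi_1,\xi_2)=r\nu,\qquad \nu=(\cos\theta,\sin\theta),\qquad \tau=(-\sin\theta,\cos\theta).$$
Subscripts $\nu,\tau$ indicate components of gradients and Hessians in this frame, for example $W_{\tau\tau}=\langle D^2W\,\tau,\tau\rangle$.

\paragraph{The exponent.} Let $G_\mu$ solve Hermite's equation
$$G''-tG'+\mu G=0,\qquad G(0)=0,\quad G'(0)=1,$$
and let $\mu_*$ be the smallest $\mu$ for which $G_\mu(1)=0$. Put
$$\boxed{\alpha\,=\,\frac1{\mu_*-1}}\qquad\text{and}\qquad a=\frac1{2\alpha}.$$
The substitution $G=e^{t^2/4}f$ shows that $\mu_*$ is the first Dirichlet eigenvalue of $-f''+(\frac{t^2}4-\frac12)f$ on $(0,1)$. Hence
\begin{equation}\label{num}
\pi^2-\tfrac12<\mu_*<\pi^2-\tfrac14,\qquad a>4.18,\qquad \alpha<\tfrac18 .
\end{equation}
Numerically, $\mu_*\approx 9.440$ and $\alpha\approx0.1185$.

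\begin{thm}[Boundary regularity]\label{main} The solution of \eqref{dir} belongs to $C^{1,\alpha}(\overline\Omega)$, and
$$|\nabla u(z)-\nabla u(z')|\,\le\,C(\Omega)\,\|g\|_{C^2}\,|z-z'|^{\alpha},\qquad z,z'\in\overline\Omega.$$
\end{thm}

The main step is that the tangential derivative attains its boundary values with twice this exponent.

\begin{thm}\label{tang} Let $z^*$ be a boundary point nearest to $z\in\Omega$ and let $\mathbf t$ be a unit tangent at $z^*$. Then
$$|\langle\nabla u(z)-\nabla g(z^*),\mathbf t\rangle|\,\le\,C(\Omega)\,\|g\|_{C^2}\,\dist(z,\partial\Omega)^{2\alpha}.$$
\end{thm}

The exponent cannot be improved, however smooth the data are.

\begin{thm}[Optimality]\label{sharp} Let $\Omega$ be a smooth bounded domain in the half-plane $y>0$, symmetric about the $y$-axis, whose intersection with the unit disk is the upper half-disk. Let $g=x+xy$ on $\partial\Omega$. Then $u$ is not of class $C^{1,\alpha'}$ up to the boundary near the origin for any $\alpha'>\alpha$. In particular, $u\notin C^{1,1/3}(\overline\Omega)$.
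\end{thm}

\paragraph{The method.} One of our steps resembles an argument of E. Lindgren and P. Lindqvist \cite{LL}. In a convex ring they integrate a divergence of one sign over a region bounded by streamlines and level curves, on which the flux is known. This bounds the speed $|\nabla u|$ on one curve by the speed on another, although second derivatives are missing. Their sign comes from convexity, which we do not have. We work with another divergence, the Jacobian of the map
$$M(z)\,=\,z-\nabla W(\nabla u(z)),\qquad\text{where}\quad W_{\theta\theta}+rW_r=0.$$
This Jacobian always has a sign, and a flux argument gives a maximum principle (Proposition \ref{flux}). It lets us pass estimates from high speeds down to lower ones.

The equation for $W$ is the hodograph transform of $\Delta_\infty u=0$. It is a heat equation with $-\log r$ as time. K. Brustad \cite{B} used it to find the potential in a square, and a related heat equation is central in \cite{X}. The sign of $\det D^2u$ itself was exploited in \cite{KZZ}.

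The exponent arises as follows. If $u=x$ on a side $y=0$, the gradient on this side lies on the line $\xi_1=1$. Near the point $(1,0)$, where the streamlines are tangent to the boundary, this line is almost the parabola $\theta^2=2\log r$. Inside a parabola, solutions of the heat equation with zero lateral values decay like powers, given by the eigenvalues of Hermite's equation on $(-1,1)$. The first eigenfunction $1-t^2$ only translates the solution along the side. The second one is $G_{\mu_*}$.

\section{Preliminaries}

The letters $C$ and $c$ denote positive constants which may change from line to line. We use the comparison principle \cite{J}, comparison with cones \cite{CEG}, and the following known results. Throughout, $\e=1/(p-1)$.
\begin{itemize}
\item The solution of \eqref{dir} belongs to $C^1(\overline\Omega)$, by \cite[Theorem 1.1]{WY}.
\item Let $u$ be $\infty$-harmonic near the closure of a smooth bounded plane domain. The $p$-harmonic functions $v_p$ with the boundary values $u$ converge to $u$ in $C^1_{loc}$ as $p\to\infty$. See \cite{BDM}, \cite{J} and, for the gradients, \cite{X}.
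\item A non-constant $p$-harmonic function $v$ in the plane belongs to $C^1\cap W^{2,2}_{loc}$ and has isolated critical points, see \cite{BI}, \cite{M}. Elsewhere it is smooth and $v_{\nu\nu}+\e v_{\tau\tau}=0$ in the frame of $\xi=\nabla v$.
\end{itemize}

\paragraph{Hermite functions.} By Sturm's theory, $G_\mu>0$ on $(0,1]$ when $\mu<\mu_*$, while $G_\mu(1)<0$ when $\mu$ is slightly larger than $\mu_*$. Also $G'_{\mu_*}(1)<0$. Differentiating the equation twice gives $G_\mu''=-(\mu-1)G_{\mu-2}$. We need the even function
$$H_\mu\,=\,G_\mu'-tG_\mu''\,=\,(1-t^2)G_\mu'+\mu tG_\mu,\qquad H_\mu(0)=1,\quad H_\mu(1)=\mu G_\mu(1).$$

\paragraph{Profiles.} We call $W=W(\xi)$ a \emph{profile} in an open set $U$ if it is the limit in $C^1_{loc}(U)$, as $\e\to0$, of functions $W^\e\in C^2(U)$ satisfying
\begin{equation}\label{hod}
\e W^\e_{\nu\nu}+W^\e_{\tau\tau}=0\qquad\text{in } U\setminus\{0\}.
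\end{equation}
Affine functions are profiles. Linear combinations, rotations, reflections, dilations and $C^1_{loc}$-limits of profiles are profiles. We use two families.

First, $r^{j^2}\cos(j\theta-\theta_0)$ with $j\ge2$ is a profile in any sector, and in the whole plane if $j$ is an integer. To obtain $W^\e$, replace the exponent $j^2$ by the positive root $k$ of $\e k(k-1)+k=j^2$.

Second, in the region $r>1$, $|\theta|<\pi/2$ we define
$$W_\mu=s^{\mu/2}G_\mu(t),\qquad s=\log r,\quad t=\frac{\theta}{\sqrt{2s}},\qquad 9<\mu<11.$$
To see that this is a profile, note that $e^{-k^2s}\sinh k\theta$ is one: replace $k^2$ in the exponent by the nearby root $l$ of $\e l(l+1)-l+k^2=0$. Let $P$ be its Taylor polynomial of degree nine in $k$. By difference quotients and Riemann sums,
$$\int_0^\infty\bigl(e^{-k^2s}\sinh k\theta-P\bigr)\,k^{-\mu-1}\,dk$$
is a profile, with real-analytic approximations $W^\e$. It solves $W_s+W_{\theta\theta}=0$, it is odd in $\theta$, and it has the form $s^{\mu/2}G(t)$. Thus it is a multiple of $W_\mu$. It is not zero, since the $\theta$-derivative of the integrand at $\theta=0$ is negative.

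The chain rule gives, as $s\to0$ and uniformly for bounded $t$,
\begin{equation}\label{exp}
\begin{aligned}
\partial_1W_\mu&=s^{(\mu-2)/2}\Bigl(\tfrac{\mu-1}2\,G_{\mu-2}(t)+O(s|t|)\Bigr),\\
\partial_2W_\mu&=s^{(\mu-1)/2}\Bigl(\tfrac1{\sqrt2}\,H_\mu(t)+O(s)\Bigr).
\end{aligned}
\end{equation}

Our basic tool is the following.

\begin{prop}\label{flux} Let $u$ be $\infty$-harmonic near the closure of a bounded open set $D$, and let $W$ be a profile in an open set containing $\nabla u(\overline D)$. Put $M(z)=z-\nabla W(\nabla u(z))$. If $\Phi\in C^1(\mathbb R^2)$ and $\partial_2\Phi<0$, then
$$\boxed{\max_{\overline D}\Phi(M)\,=\,\max_{\partial D}\Phi(M).}$$
\end{prop}

\begin{proof} \emph{Step 1}. Let $v=v_p$ approximate $u$ near $\overline D$ and put $M^\e=z-\nabla W^\e(\nabla v)$. For large $p$ this map is continuous on $\overline D$ and belongs to $W^{1,2}(D)$. Where $\nabla v\ne0$, let $A=\nu\otimes\nu+\e\,\tau\otimes\tau$. By the equations for $W^\e$ and $v$, the symmetric matrices
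$$B_1=A^{-1/2}D^2W^\e A^{-1/2},\qquad B_2=A^{1/2}D^2v\,A^{1/2}$$
have trace zero. The product of two such matrices is a multiple of a rotation. So is, therefore, $A^{-1/2}DM^\e A^{1/2}=I-B_1B_2$. It follows that
\begin{equation}\label{qr}
\det DM^\e\,\ge\,\frac\e2\,|DM^\e|^2\qquad\text{a.e.}
\end{equation}
(This is trivial if $v$ is constant.)

\emph{Step 2}. Take $k>\max_{\partial D}\Phi(M^\e)$ and let $f=(\Phi(M^\e)-k)_+$. The Jacobian of $(M_1^\e,f)$ is a divergence, and it has no flux through the boundary, because $f$ has compact support. Thus
$$0=\iint_D\det D(M^\e_1,f)\,dx\,dy=\iint_{\{f>0\}}\partial_2\Phi(M^\e)\,\det DM^\e\,dx\,dy.$$
By \eqref{qr}, $DM^\e=0$ a.e. in $\{f>0\}$. Hence $\nabla f=0$ a.e., and $f\equiv0$. This proves the assertion for $M^\e$. Finally, $M^\e\to M$ uniformly on $\overline D$.
\end{proof}

Inequality \eqref{qr} also lets us compare the gradient at two points. For an integer $j\ge2$ consider the profiles
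\begin{equation}\label{fam}
W^{(\zeta)}=\operatorname{Re}\bigl(\zeta\,r^{j^2}e^{ij\theta}\bigr),\qquad\zeta\in\mathbb C.
\end{equation}

\begin{lemma}\label{two} Let $u$ be $\infty$-harmonic near a closed rectangle $R$ centered at the origin, and let $z,z'\in\frac34R$. Assume that the real-linear map
$$T\zeta=\nabla W^{(\zeta)}(\nabla u(z))-\nabla W^{(\zeta)}(\nabla u(z'))$$
is invertible. If $T\zeta=z-z'$, then $\nabla W^{(\zeta)}(\nabla u(R))$ is not contained in $\frac1{10}R$.
\end{lemma}

\begin{proof} Suppose that it is. The map $M$ formed with $W^{(\zeta)}$ sends the distinct points $z,z'$ to the same point of $\frac{17}{20}R$. It moves every point by a vector in $\frac1{10}R$, so its degree over this image point is $1$. Since $T$ is invertible, there are $\zeta_\e\to\zeta$ for which the corresponding maps $M^\e$ satisfy $M^\e(z)=M^\e(z')$ exactly. For small $\e$ the degree is still $1$. But by \eqref{qr} the map $M^\e$ is quasiregular, so that each preimage contributes at least $1$ to the degree, see \cite{AIM}. This is a contradiction.
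\end{proof}

The case $j=2$ gives the known interior estimate (\cite{X}, \cite{STU}) in the form we need.

\begin{cor}\label{int} If $u$ is $\infty$-harmonic near the square $[-1,1]^2$ and $|\nabla u|\le L$ there, then
$|\nabla u(z)-\nabla u(z')|\le CL|z-z'|^{1/3}$ for $z,z'\in B(0,\frac12)$.
\end{cor}

\begin{proof} For $j=2$, the profile $W^{(\zeta)}$ is $|\zeta|$ times a rotation of $\xi_1^4-\xi_2^4$. Hence $|T\zeta|\ge c|\zeta||\nabla u(z)-\nabla u(z')|^3$. If the two gradients differ, Lemma \ref{two} shows that the solution of $T\zeta=z-z'$ satisfies $|\zeta|L^3\ge c$.
\end{proof}

The last tool is a Bernstein-type inequality, in which $F$ need not come from a profile.

\begin{lemma}\label{bern} Let $u$ be $\infty$-harmonic and let $F(\xi)$ and $d(z)$ be of class $C^2$. Suppose that $F(\nabla u)-d$ has an interior local maximum at a point $z_0$ where $\xi=\nabla u(z_0)\ne0$ and $F_\tau(\xi)\ne0$. Then, at this point,
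\begin{equation}\label{berneq}
d_\nu^2\,F_{\tau\tau}\,\le\,\frac2r\,d_\nu d_\tau F_\tau+d_{\nu\nu}F_\tau^2 .
\end{equation}
\end{lemma}

\begin{proof} Adding $|z-z_0|^4$ to $d$, we make the maximum strict. Then, with $v=v_p$, the function $F(\nabla v)-d$ has local maxima at points $z_p\to z_0$, near which $v$ is smooth. Write $b=v_{\nu\tau}$ and $n=v_{\tau\tau}$, so that $v_{\nu\nu}=-\e n$. At $z_p$ we have $D^2v\,\nabla F=\nabla d$, that is,
$$-\e nF_\nu+bF_\tau=d_\nu,\qquad bF_\nu+nF_\tau=d_\tau.$$
Thus $n$ stays bounded and $b\to d_\nu/F_\tau$ as $p\to\infty$. With $A$ as above, differentiation of $\operatorname{tr}(AD^2v)=0$ yields
$$\operatorname{tr}(AD^2\partial_kv)=-2(1-\e)\frac{b}{|\nabla v|}\,\langle\tau,\nabla\partial_kv\rangle.$$
Moreover, $D^2v\,A\,D^2v=(b^2+\e n^2)(\e\,\nu\otimes\nu+\tau\otimes\tau)$. Therefore, at $z_p$,
\begin{align*}
0&\ge\operatorname{tr}\bigl(AD^2(F(\nabla v)-d)\bigr)\\
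&=(b^2+\e n^2)(\e F_{\nu\nu}+F_{\tau\tau})-2(1-\e)\frac{b\,d_\tau}{|\nabla v|}-d_{\nu\nu}-\e d_{\tau\tau}.
\end{align*}
Let $p\to\infty$ and multiply by $F_\tau^2$.
\end{proof}

\section{Estimates for the Gradient}\label{est}

\paragraph{The tangential derivative.} We work in a normalized situation. Let
$$\Omega_1=\{y>\varphi(x)\}\cap B(0,1),\qquad\varphi(0)=\varphi'(0)=0,\quad|\varphi''|\le1.$$
Let $u\in C^1(\overline{\Omega_1})$ be $\infty$-harmonic in $\Omega_1$, with
$$|\nabla u|\le1,\qquad\Bigl|\frac{d^2}{dx^2}u(x,\varphi(x))\Bigr|\le1,\qquad\gamma=u_x(0)\ge0.$$
All constants will be independent of $u$, $\varphi$ and $\gamma$. Put
$$q=q(\xi)=\xi_1-\gamma,\qquad d(z)=y+4x^2.$$
On the graph of $\varphi$ we have $|q(\nabla u)|\le2|x|$. On the circular part of $\partial\Omega_1$ we have $d\ge1$ and $|q(\nabla u)|\le2$. Hence
\begin{equation}\label{bd}
d\ge\tfrac72x^2\quad\text{in }\overline{\Omega_1},\qquad d\ge\tfrac14\,q(\nabla u)^2\quad\text{on }\partial\Omega_1.
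\end{equation}
We measure how close to the origin the gradient can take the value $\xi$ by
$$\psi(\xi)=\min\{d(z)\,|\,z\in\overline{\Omega_1},\ \nabla u(z)=\xi\}.$$
Here $\psi=+\infty$ if the value is not taken, in particular if $|\xi|>1$. Our aim is the bound $\psi\ge c|q|^a$.

\begin{lemma}\label{comp} Let $W$ be a profile in $U$ whose gradient $(X,Y)$ is continuous on $\overline U$. Assume, for some constant $\eta$, that
\begin{itemize}
\item $Y+4X^2\le\eta+q^2/12$ in $U\cap\{|\xi|\le1\}$,
\item $Y+4X^2\le\eta+\psi/3$ on $\partial U$.
\end{itemize}
Then $Y-8X^2\le\eta+3\psi$ in $U$.
\end{lemma}

\begin{proof} Take $\Phi=-d$. On the set where $\nabla u\in\overline U$ we have $\Phi(M)=Y-y-4(x-X)^2$, with $X,Y$ evaluated at $\nabla u$. Since $\frac12x^2-X^2\le(x-X)^2\le2x^2+2X^2$, the first inequality in \eqref{bd} gives
$$Y-8X^2-3d\,\le\,\Phi(M)\,\le\,Y+4X^2-\tfrac13d.$$
By the assumptions and \eqref{bd}, $\Phi(M)\le\eta$ on the boundary of the open set $\{z\in\Omega_1\,|\,\nabla u(z)\in U\}$. Proposition \ref{flux}, applied to an exhaustion of this set, shows that $\Phi(M)\le\eta$ in all of it.
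\end{proof}

We first treat values $\xi$ near the $\xi_1$-axis.

\begin{lemma}\label{axis} There are absolute constants $K\ge2$ and $c_0,c>0$ such that $\psi\ge c|q|^a$ on the set $\mathcal A$ of points $\xi$ satisfying
$$\xi_2^2\,\le\,\begin{cases}\frac23\,\gamma|q|&\text{if }-K\gamma\le\xi_1\le\gamma,\\ c_0(\gamma+|q|)|q|&\text{otherwise.}\end{cases}$$
\end{lemma}

\begin{proof} We apply Lemma \ref{comp} four times. Each time $\lambda>0$ is small, and only points with $|\xi|\le1$ matter.

\medskip\emph{Step 1: speeds well above $\gamma$}. Let $j=\frac94$ and $a_0=j^2-1=\frac{65}{16}$. By \eqref{num}, $a_0<a$. Take $W=\lambda r^{j^2}\sin j\theta$ in the sector $U=\{|\theta|<\pi/j\}$. Then $|\nabla W|\le C\lambda r^{a_0}$ and
\begin{equation}\label{sector}
Y=\lambda r^{j^2-1}\bigl(j^2\sin\theta\sin j\theta+j\cos\theta\cos j\theta\bigr).
\end{equation}
As $\pi/j<\pi/2$, we have $Y\le-c\lambda r^{a_0}$ on the two rays, and so $Y+4X^2\le0$ there. In $U$ we have $r\le C\xi_1\le C(\gamma+|q|)$. Thus the assumptions hold with $\eta=C\lambda\gamma^{a_0}$. For $|\theta|\le\frac23<\frac{\pi}{2j}$ we have $Y\ge c\lambda r^{a_0}$. The same argument applies to $W(-\xi_1,\xi_2)$. Fixing $K$ large, we obtain
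\begin{equation}\label{s1}
\psi\ge c\,r^{a_0}\ge c\,r^a\quad\text{if } K\gamma\le r\le1\text{ and }\min\{|\theta|,|\theta-\pi|\}\le\tfrac23.
\end{equation}
For small $c_0$ this covers the points of $\mathcal A$ with $\xi_1<-K\gamma$, and those with $q>0$ and $r\ge K\gamma$. We may now assume that $\gamma>0$.

\medskip\emph{Step 2: intermediate speeds}. We claim that for each $\delta\in(0,1)$
\begin{equation}\label{s2}
\psi\ge c(\delta)\gamma^a\quad\text{if } q\ge\delta\gamma,\quad r<K\gamma,\quad|\theta|\le\tfrac12 .
\end{equation}
Let $\xi^0$ be such a point, with polar coordinates $r_0,\theta_0$. Take
$$U=\{0<r<K\gamma,\ |\theta-\theta_0|<\pi/j\},\qquad \pi/j\le\tfrac16,$$
and let $W$ be the multiple of $r^{j^2}\sin j(\theta-\theta_0)$ for which $Y(\xi^0)=\lambda\gamma^a$. Then $|\nabla W|\le2j(r/r_0)^{j^2-1}\lambda\gamma^a$. If $j=j(\delta)$ is large, the points of $U$ with $q\le\delta\gamma/2$ have $r\le(1-\delta/5)r_0$, and hence $|\nabla W|\le\lambda\gamma^a/4$ there. In all of $U$ we have $|\nabla W|\le C(\delta)\lambda\gamma^a$.

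Put $\eta=\lambda\gamma^a/2$ and choose $\lambda=\lambda(\delta)$ small. Since $\gamma^a\le\gamma^2$, the first assumption of Lemma \ref{comp} holds. The second holds on the two rays, where $Y\le0$, and on the arc $r=K\gamma$ by \eqref{s1}. The conclusion at $\xi^0$ is \eqref{s2}.

\medskip\emph{Step 3: speeds just above $\gamma$}. This is where the exponent is decided. Fix $\kappa\in(0,\frac12)$ such that $\mu=\mu_*+2\kappa$ satisfies $G_\mu(1)<0$. Take
$$W(\xi)=\lambda\gamma^{a+1}\,(W_{\mu_*}+W_\mu)(\xi/\gamma),\qquad U=\{q>0,\ s<s_0\},$$
where now $s=\log(r/\gamma)$, $t=\theta/\sqrt{2s}$, and $s_0$ is small. In $U$ we have $e^{-s}<\cos\theta\le e^{-\theta^2/2}$, so that $|t|<1$. Moreover,
$$\tilde q:=q/\gamma=e^s\cos\theta-1=s(1-t^2)+O(s^2).$$
Since $H_{\mu_*}(\pm1)=0$ and $H_\mu(\pm1)<0$, we have
$$H_{\mu_*}\le C(1-t^2),\qquad H_\mu\le C(1-t^2)-c\qquad\text{on }[-1,1].$$
For small $s_0$, the expansions \eqref{exp} give
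$$Y\le\lambda\gamma^a\bigl(Cs^{a-1}\tilde q-c\,s^{a+\kappa}\bigr),\qquad|X|\le C\lambda\gamma^as^{a-1/2}.$$
Now $Cs^{a-1}\tilde q\le\tilde q^2+C's^{2a-2}$ and $2a-2>a+\kappa$. We can therefore fix $s_0$, independently of $\lambda\le1$, so that
$$Y+4X^2\le\lambda\gamma^a\bigl(\tilde q^2-c\,s^{a+\kappa}\bigr)\qquad\text{in }\overline U.$$
This is at most $\lambda q^2$, and it is non-positive on the line $q=0$. On the arc $s=s_0$ it is positive only where $\tilde q$ exceeds a fixed positive number, and there \eqref{s2} applies. Thus for small $\lambda$ Lemma \ref{comp} holds with $\eta=0$.

Since $H_{\mu_*}(0)=H_\mu(0)=1$, there is a $t_0>0$ such that, $s_0$ being small,
$$3\psi\ge Y-8X^2\ge c\,\gamma^as^a\ge c\,q^a\qquad\text{in }U\cap\{|t|\le t_0\}.$$
A point of $\mathcal A$ with $0<\tilde q\le\delta$ satisfies $\theta^2\le c_0\tilde q$ and $\tilde q/2\le s\le C\tilde q$. It belongs to the last set if $c_0$ and $\delta$ are small. Together with \eqref{s1} and \eqref{s2}, this covers all points of $\mathcal A$ with $q>0$.

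\medskip\emph{Step 4: the range $-K\gamma\le\xi_1<\gamma$}. Let $\xi^0\in\mathcal A$ lie in this range and put $q_0=q(\xi^0)$. In $U=\mathbb R^2$ take the profile
$$W=\lambda\bigl(\gamma^3\xi_2-\tfrac12r^4\sin2\theta\bigr)=\lambda\bigl(\gamma^3\xi_2-\xi_1\xi_2|\xi|^2\bigr).$$
Then $X=-\lambda\xi_2(3\xi_1^2+\xi_2^2)$ and
$$Y=\lambda(\gamma^3-\xi_1^3-3\xi_1\xi_2^2)=-3\lambda\gamma\xi_2^2-\lambda q\,(\gamma^2+\gamma\xi_1+\xi_1^2+3\xi_2^2).$$
If $|\xi|\le1$ and $\lambda/\gamma$ is small, Young's inequality yields
$$Y+4X^2\le-3\lambda\gamma\xi_2^2+\tfrac1{24}q^2+C\lambda^2(\gamma^4+q^4+\xi_2^2)\le\tfrac1{12}q^2+C\lambda^2\gamma^4.$$
So we can take $\eta=C\lambda^2\gamma^4$. At $\xi^0$ we have $|X|\le C\lambda\gamma^2$. If $\xi_1^0\ge0$, the condition $\xi_2^2\le\frac23\gamma|q|$ gives
$$Y\ge\lambda|q_0|(\gamma^2-\gamma\xi_1+\xi_1^2)\ge\tfrac34\lambda\gamma^2|q_0|$$
at this point. If $\xi_1^0<0$, then $Y\ge\lambda\gamma^3\ge c\lambda\gamma^2|q_0|$. Hence
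$$3\psi(\xi^0)\ge c\lambda\gamma^2|q_0|-C\lambda^2\gamma^4.$$
Choose $\lambda$ to be a small multiple of $|q_0|$, which is allowed because $|q_0|\le(K+1)\gamma$. We get $\psi(\xi^0)\ge c\gamma^2q_0^2\ge c\,q_0^4\ge c|q_0|^a$.
\end{proof}

\begin{prop}\label{tangprop} In $\Omega_1$ we have
$$\boxed{|u_x-\gamma|\,\le\,C\,(y+4x^2)^{2\alpha}.}$$
\end{prop}

\begin{proof} Let $F=\lambda|q|^a$. We show that $F(\nabla u)\le d$ if $\lambda$ is a small absolute constant. Otherwise $F(\nabla u)-d$ has a positive maximum. By \eqref{bd} and Lemma \ref{axis} it is attained at an interior point where $\xi=\nabla u\notin\mathcal A$ and $q\neq0$. Outside $\mathcal A$ we have $\xi_2^2\ge c(\gamma+|q|)|q|$. Since $|\xi_1|\le\gamma+|q|$, it follows that
$$|q|\le C|\xi_2|,\qquad|q|\le C\sin^2\theta.$$
The maximum is positive, so $x^2\le d<F\le C\lambda\sin^4\theta$. Consequently,
$$d_\nu=\sin\theta+8x\cos\theta=\bigl(1+O(\sqrt\lambda)\bigr)\sin\theta,\qquad d_\tau=\cos\theta+O(\sqrt\lambda\,|\sin\theta|).$$
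Furthermore, $d_{\nu\nu}\le8$ and
$$F_\tau=-\frac{aF\sin\theta}q\ne0,\qquad F_{\tau\tau}=\frac{a(a-1)F\sin^2\theta}{q^2}.$$
Inequality \eqref{berneq} becomes
$$a-1\,\le\,-2\,\frac{d_\tau}{d_\nu}\,\frac q{\xi_2}+\frac{8aF}{d_\nu^2}\,=\,-\frac{2\xi_1q}{\xi_2^2}\bigl(1+O(\sqrt\lambda)\bigr)+O(\sqrt\lambda).$$
The number $-2\xi_1q/\xi_2^2$ is positive only if $0<\xi_1<\gamma$. In that case it is at most $3$, because $\xi_2^2>\frac23\gamma|q|$. Thus $a\le4+O(\sqrt\lambda)$, which contradicts \eqref{num}.
\end{proof}

\paragraph{The full gradient.} Next we show that control of one partial derivative in a long rectangle controls the whole gradient. This is an interior result.

\begin{prop}\label{full} Let $0<\delta\le1$ and $|\gamma|\le1$. Suppose that $u$ is $\infty$-harmonic near the rectangle $|x|\le4\delta^{-2}$, $|y|\le1$, and that
$$|\nabla u|\le1,\qquad|u_x-\gamma|\le\delta^2$$
there. Then, with an absolute constant $C$,
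$$|\nabla u(z)-\nabla u(z')|\le C\delta\,|z-z'|^{1/4},\qquad z,z'\in B(0,\tfrac12).$$
\end{prop}

\begin{proof} \emph{Step 1: an upper bound for the speed}. Let $m(x)=\frac12(u(x,1)-u(x,-1))$. We claim that
\begin{equation}\label{chord}
u_y(x,y)^2\le m(x)^2+10\delta^2\qquad\text{if }|x|\le2\delta^{-2},\ |y|<1.
\end{equation}
We may assume that $u_y>0$ at $z=(x,y)$. Choose $y_1<y$ with $u(x,y_1)<u(z)$, and let $k=(u(x,1)-u(z))/(1-y)$. On each side of the rectangle $|x'-x|\le2\delta^{-2}$, $y_1\le y'\le1$ we have
$$u(z')-u(z)\le\bigl((|\gamma|+2\delta^2)^2+k_+^2\bigr)^{1/2}|z'-z|.$$
By comparison with cones this holds inside as well. Hence $|\nabla u(z)|^2\le\gamma^2+8\delta^2+k_+^2$, and so $u_y(z)^2\le k_+^2+10\delta^2$. Applying this to $-u(x,-y)$ gives the same bound with the slope $k'=(u(z)-u(x,-1))/(1+y)$. Since $m(x)$ is a convex combination of $k$ and $k'$, \eqref{chord} follows.

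After a reflection, $m=m(0)\ge0$. Put
$$\xi^0=(\gamma,m),\qquad S=|\xi^0|,\qquad\ell=\frac1{m+\delta},\qquad R=\{|x|\le2\ell,\ |y|\le1\}.$$
Note that $\frac12\le\ell\le\frac1\delta$. As $|m(x)-m|\le\delta^2|x|$, we have in $R$
\begin{equation}\label{upper}
|\nabla u|^2\le S^2+C\delta^2,\qquad|u_y|\le\sqrt{m^2+C\delta^2}\le m+C\delta^2\ell.
\end{equation}
The mean value of $u_y$ on the segment $x=0$ is $m$. Together with \eqref{upper} and the bound for $u_x$ this gives
\begin{equation}\label{flat}
|u(z)-u(0)-\langle\xi^0,z\rangle|\le C\delta^2\ell\qquad\text{in }R.
\end{equation}
Let $N$ be a large absolute constant, to be fixed in Step 3. Until then the other constants do not depend on it. If $S\le N\delta$, the proposition follows from \eqref{upper} and Corollary \ref{int}. So assume that $S>N\delta$.

\medskip\emph{Step 2: two points}. Choose an integer $j\ge2$ with $S/(N\delta)<j\le2S/(N\delta)$. Let $\mathbf e=\xi^0/S$. In the rest of the proof the angle $\theta$ is measured from $\mathbf e$. We write $\rho=(r/S)^{j^2-1}$ and normalize the family \eqref{fam} so that
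$$\nabla W^{(\zeta)}(\xi)=T_\xi\zeta=\rho\Bigl(\operatorname{Re}(\zeta e^{ij\theta})\,\nu-\frac1j\operatorname{Im}(\zeta e^{ij\theta})\,\tau\Bigr).$$
By \eqref{upper}, both $\rho$ and $(r/S)^{j^2-2}$ are at most $2$ on $\nabla u(R)$ if $N$ is large. Hence $|T_\xi\zeta|\le2|\zeta|$ there, and the $y$-component of $T_\xi\zeta$ is bounded by
$$2|\zeta|\Bigl(\frac{|u_y|}S+\frac1j\Bigr)\le\frac{CN|\zeta|}{S\ell}.$$
Thus, for a small absolute $c_1$,
\begin{equation}\label{small}
\nabla W^{(\zeta)}(\nabla u(R))\subset\tfrac1{10}R\qquad\text{if }|\zeta|\le\Lambda:=c_1S\ell/N.
\end{equation}
Introduce the norm and the distance
$$\|w\|=|\langle w,\mathbf e\rangle|+j|\langle w,\mathbf e^\perp\rangle|,\qquad\sigma(\xi,\xi')=|\rho-\rho'|^{1/2}+j|\theta-\theta'|,$$
and let $\mathcal N=\{\xi\,|\,\sigma(\xi,\xi^0)\le\frac12\}$. Take distinct $\xi,\xi'\in\mathcal N$ and put $T=T_\xi-T_{\xi'}$ and $\sigma=\sigma(\xi,\xi')$. In $\mathcal N$ the derivatives of $T_\xi\zeta$ with respect to $\rho$ and $j\theta$ have $\|\cdot\|$-norm at most $C|\zeta|$. Therefore $\|T\zeta\|\le C\sigma|\zeta|$.

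In the basis $\mathbf e,\mathbf e^\perp$ we have $T_\xi=\rho\,O_\theta\operatorname{diag}(1,-1/j)\,O_{j\theta}$, where $O_\theta$ is the rotation by $\theta$. Multiplying out, we find
$$j\,|\det T|=(\rho-\rho')^2+\rho\rho'E(\theta-\theta'),$$
where
$$E(\omega)=2-2\cos\omega\cos j\omega-\Bigl(j+\frac1j\Bigr)\sin\omega\sin j\omega.$$
Here $E(0)=E'(0)=0$ and $E''(\omega)=j^{-1}(j^2-1)^2\sin\omega\sin j\omega$. Thus $E(\omega)\ge c(j\omega)^4$ for $|j\omega|\le1$, and $j|\det T|\ge c\sigma^4$. By Cramer's rule, $|\zeta|\le C\sigma^{-3}\|T\zeta\|$. Now Lemma \ref{two} and \eqref{small} imply
\begin{equation}\label{star}
\|z-z'\|\,\ge\,c_2\Lambda\,\sigma\bigl(\nabla u(z),\nabla u(z')\bigr)^3
\end{equation}
whenever $z,z'\in\frac34R$ and both gradients lie in $\mathcal N$. We may take $c_2\le1$.

\medskip\emph{Step 3: the gradient stays in $\mathcal N$}. Let $z\in B(0,\frac12)$. The segment of length $c_2\Lambda/100$ starting at $z$ in the direction $\mathbf e$ lies in $\frac34R$. By \eqref{flat} it contains a point $z_1$ with
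$$\langle\nabla u(z_1),\mathbf e\rangle\ge S-C\delta^2\ell/\Lambda\ge S-CN\delta^2/S.$$
In view of \eqref{upper}, the coordinates of $\nabla u(z_1)$ satisfy $|1-r/S|+\theta^2\le CN\delta^2/S^2$, and hence $|\rho-1|+j^2\theta^2\le C/N$. We fix $N$ so large that $\sigma(\nabla u(z_1),\xi^0)\le\frac14$. Suppose that the gradient leaves $\mathcal N$ on the way from $z_1$ to $z$. At the first exit point its $\sigma$-distance from $\nabla u(z_1)$ is at least $\frac14$, which contradicts \eqref{star}. Thus $\nabla u(z)\in\mathcal N$.

\medskip\emph{Step 4}. In $\mathcal N$ we have $|\xi-\xi'|\le C\delta\,\sigma(\xi,\xi')$, and $j/\Lambda\le C/(\delta\ell)$. For $z,z'\in B(0,\frac12)$ inequality \eqref{star} therefore gives
\begin{equation}\label{one}
|\nabla u(z)-\nabla u(z')|\le C\delta\Bigl(\frac{|z-z'|}{\delta\ell}\Bigr)^{1/3}.
\end{equation}
In $\mathcal N$ we also have $|r^2-S^2|\le C\delta^2$. Since $|u_x-\gamma|\le\delta^2$, it follows that $|u_y^2-m^2|\le C\delta^2$ in $B(0,\frac12)$. Combined with $|u_y-m|\le C\delta$, this shows that $|u_y-m|\le C\delta^2\ell$. Hence
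\begin{equation}\label{other}
|\nabla u(z)-\nabla u(z')|\le C\delta\,(\delta\ell).
\end{equation}
The geometric mean of \eqref{one} and \eqref{other}, with the weights $\frac34$ and $\frac14$, is the desired estimate.
\end{proof}

\section{Proofs of the Regularity Theorems}

By comparison with cones, $|\nabla u|\le C\|g\|_{C^2}$ in $\Omega$. Dilate $\Omega$ by a large factor depending only on $\Omega$, and divide $u$ by $C(\Omega)\|g\|_{C^2}$. Then the normalization of Section \ref{est} holds at every boundary point after a rigid motion. The condition $\gamma\ge0$ is arranged by a reflection.

\begin{proof}[Proof of Theorem \ref{tang}] Place $z^*$ at the origin, so that $z=(0,h)$ with $h=\dist(z,\partial\Omega)$. If $h<1$, apply Proposition \ref{tangprop}. If $h\ge1$, the bound for $|\nabla u|$ suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Let $z_0=(0,h)$ be as above, with $h$ small, and put $\delta=C_0h^\alpha$ with $C_0\ge1$. Since $\alpha<\frac14$, the rectangle
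$$|x|\le2h\delta^{-2},\qquad|y-h|\le h/2$$
satisfies $x^2\le h/2$. It therefore lies in $\Omega_1$, and $y+4x^2\le4h$ there. If $C_0$ is large, Proposition \ref{tangprop} gives $|u_x-\gamma|\le\delta^2$ in this rectangle. Apply Proposition \ref{full} to $\frac2h\,u(z_0+\frac h2z)$. For $|z-z_0|<h/4$ we obtain
$$|\nabla u(z)-\nabla u(z_0)|\le Ch^\alpha\Bigl(\frac{|z-z_0|}h\Bigr)^{1/4}\le C|z-z_0|^\alpha.$$
When $h$ is not small, the final bound follows from Corollary \ref{int}.

Thus the estimate holds whenever $|z-z_0|<\frac14\dist(z_0,\partial\Omega)$. For any other two nearby points, move both of them inwards by a distance comparable to $|z-z_0|$, in steps whose lengths grow geometrically. The increments of $\nabla u$ form a geometric series with sum at most $C|z-z_0|^\alpha$, and the estimate already proved applies to the two endpoints.
\end{proof}

\section{The Gradient on a Straight Side}

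In this section we prove Theorem \ref{sharp}. We need a barrier, which is the Legendre transform of $W_\mu$.

\begin{lemma}\label{barrier} Let $\mu<\mu_*$ be sufficiently close to $\mu_*$, and put $\beta=1/(\mu-1)$. There is a function $V$ on a closed upper half-disk about the origin, $\infty$-harmonic in its interior, such that
\begin{itemize}
\item $V-x$ has Lipschitz constant at most $\frac12$,
\item $V(0,y)=0$, and $V(x,0)\le x$ for $x\ge0$,
\item $V-x\ge c\,y^{1+\beta}$ for small $y$ on a curve $x=c'y^{1-\beta}$, where $c,c'>0$.
\end{itemize}
\end{lemma}

\begin{proof} \emph{Step 1: signs}. The function $w=e^{-t^2/2}\bigl((1-t^2)G_\mu'+2tG_\mu\bigr)$ satisfies
$$w'=-(\mu-2)e^{-t^2/2}(1-t^2)G_\mu<0\quad\text{in }(0,1),\qquad w(1)>0.$$
Hence $H_\mu=e^{t^2/2}w+(\mu-2)tG_\mu>0$ on $[0,1]$. On the other hand, $H_{\mu_*}(1)=0$ and $H_{\mu_*}'(1)=(\mu_*-2)G_{\mu_*}'(1)<0$. So there is a $t_1>1$ such that, for $\mu$ close to $\mu_*$,
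$$H_\mu(t_1)<0,\qquad G_{\mu-2}>0\ \text{ on }(0,t_1].$$
Let $(X,Y)=\nabla W_\mu$ in the region $0<s\le s_0$, $|t|\le t_1$. If $s_0$ is small, then by \eqref{exp} the function $X$ has the sign of $t$, while $Y>0$ for $|t|\le1$ and $Y<0$ for $|t|=t_1$. We may also assume that $|\xi-(1,0)|\le\frac12$ in this region.

\medskip\emph{Step 2: construction}. Let $Q=\{s_1\le s\le s_0,\ |t|\le t_1\}$. The map $\nabla W_\mu$ sends the sides $|t|=t_1$ into $\{y<0\}$. It sends the arc $s=s_0$ outside a closed disk of some radius $\rho_0>0$ about the origin. Given $\rho_1\in(0,\rho_0)$, it sends the arc $s=s_1$ into $B(0,\rho_1)$ if $s_1$ is small. The image of $\partial Q$ meets the $y$-axis only at the two points with $t=0$, and it crosses the axis there. Hence $\nabla W_\mu$ has degree $\pm1$ over the half-annulus $\{y\ge0,\ \rho_1\le|z|\le\rho_0\}$. The same is true of $\nabla W^\e$ for small $\e$, where $W^\e$ are the analytic approximations of $W_\mu$.

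Equation \eqref{hod} is elliptic. At a critical point of $W^\e-\langle z,\xi\rangle$, the first non-constant Taylor term is therefore a harmonic polynomial after a linear change of variables. If its degree is $n\ge2$, the critical point is isolated and has index $1-n$. It follows that each $z$ in the half-annulus has exactly one preimage $\xi^\e(z)\in Q$ under $\nabla W^\e$, and that $D^2W^\e$ is invertible there. The function
$$V^\e(z)=\langle\xi^\e(z),z\rangle-W^\e(\xi^\e(z))$$
has the gradient $\xi^\e$ and the Hessian $(D^2W^\e)^{-1}$. By \eqref{hod} it is $p$-harmonic.

Let $\e\to0$ and then $\rho_1\to0$ along subsequences. We obtain a function $V$ on the closed half-disk of radius $\rho_0$ which is $\infty$-harmonic inside and has the required Lipschitz constant. For each $z\ne0$ there is a $\xi$ with $0<s\le s_0$ and $|t|\le t_1$ such that
$$z=\nabla W_\mu(\xi),\qquad V(z)-x=(\xi_1-1)X+\xi_2Y-W_\mu.$$
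Insert \eqref{exp} and use the identity $\mu G_\mu=tH_\mu+(\mu-1)(1-t^2)G_{\mu-2}$. This gives
\begin{equation}\label{V}
V(z)-x=\frac{\mu-1}\mu\,s^{\mu/2}\Bigl(\frac{\mu-2}2(1-t^2)G_{\mu-2}(t)+tH_\mu(t)+O(s)\Bigr).
\end{equation}

\medskip\emph{Step 3: verification}. If $x=0$, then $t=0$, so that $\xi_2=W_\mu=0$ and $V=0$. If $x>0$ and $y=0$, then $t>0$ and $H_\mu(t)=O(s)$. For small $s_0$ this forces $t\ge1+c$, and then \eqref{V} is negative.

Finally, on the curve $x=c'y^{1-\beta}$ the powers of $s$ in \eqref{exp} cancel:
$$\tfrac{\mu-1}2\,G_{\mu-2}(t)+O(st)=c'\Bigl(\tfrac1{\sqrt2}H_\mu(t)+O(s)\Bigr)^{1-\beta}.$$
If $c'$ is small, this implies first $0<t\le\frac12$ and then $t\ge c$. Thus $s$ is comparable to $y^{2\beta}$, and for small $y$ formula \eqref{V} gives $V-x\ge c\,y^{\mu\beta}=c\,y^{1+\beta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}] By uniqueness, $u$ is odd in $x$. Hence $w=u-x$ vanishes on both axes near the origin.

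Let $V$ be as in Lemma \ref{barrier}. Its properties are preserved, with other constants $c,c'$, when it is replaced by $\lambda V(z/\lambda)$. We may therefore assume that it is defined on $\overline\Omega$. For $x\ge0$ we have $V-x\le\frac12\min\{x,y\}$. A point of $\partial\Omega$ with $x,y>0$ has $|z|\ge1$, so that $xy\ge\frac12\min\{x,y\}$ there. Thus $V\le u$ on the boundary of $\Omega\cap\{x>0\}$, and by comparison also inside. Consequently, for every $\beta>\alpha$ close to $\alpha$,
\begin{equation}\label{low}
\frac{w(x,y)}y\,\ge\,c\,y^\beta\qquad\text{when }x=c'y^{1-\beta}\text{ and $y$ is small.}
\end{equation}

Suppose now that $\nabla u$ is H\"older continuous near the origin with an exponent $\alpha'>\alpha$. By Theorem \ref{tang} we have $|w_x(x,h)|\le Ch^{2\alpha}$ near the origin, and so $|w(x,h)|\le Cxh^{2\alpha}$ for $x>0$. The quotient $w(x,y)/y$ is a mean value of $w_y$. For $y\le h$ it follows that
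$$\frac{w(x,y)}y\,\le\,\frac{w(x,h)}h+Ch^{\alpha'}\,\le\,Cxh^{2\alpha-1}+Ch^{\alpha'}.$$
Fix $\vartheta<1$ with $\vartheta\alpha'>\alpha$ and take $h=y^\vartheta$. Then \eqref{low} yields
$$c\,y^\beta\,\le\,Cy^{1-\beta-\vartheta(1-2\alpha)}+Cy^{\vartheta\alpha'}\qquad\text{for small }y.$$
For $\beta=\alpha$ the exponents on the right are $\alpha+(1-\vartheta)(1-2\alpha)$ and $\vartheta\alpha'$, and both exceed $\alpha$. So both exceed $\beta$ when $\beta$ is close to $\alpha$. Letting $y\to0$ we reach a contradiction.
\end{proof}

\paragraph{Epilogue.} The solution in Theorem \ref{sharp} remains $\infty$-harmonic when idle variables are added. Hence a local boundary estimate with an exponent above $\alpha$ fails in every dimension $n\ge2$. Our proof of Theorem \ref{main} is confined to the plane, and we do not know whether the same exponent is valid for $n\ge3$.

\end{document}
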